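\documentclass[reqno,10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{wide,labelindent=0pt,label=(\arabic*),itemsep=2pt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\del}{\partial\!\Orb}
\newcommand{\VV}{\mathbb V}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
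\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sF}{\mathsf F}
\newcommand{\sT}{\mathsf T}
\newcommand{\sa}{\mathsf a}
\newcommand{\sv}{\mathsf v}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Lt}{\otimes^{\mathbf L}}

\begin{document}
\title{The Arithmetic Fundamental Lemma for orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We formulate and prove an arithmetic fundamental lemma for the Gan--Gross--Prasad pair $SO_{m-1}\times SO_m$ over $\QQ_p$, for all $m$ and all odd $p$. It equates the intersection numbers of diagonal cycles on orthogonal Rapoport--Zink spaces with derivatives of metaplectic orbital integrals.
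\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
The local problem of this article comes from a global conjecture. Let $V^\flat\subset V$ be quadratic spaces over $\QQ$ of signatures $(m-3,2)$ and $(m-2,2)$. The Shimura variety of $SO(V^\flat)$ embeds diagonally into that of $SO(V^\flat)\times SO(V)$. The arithmetic Gan--Gross--Prasad conjecture \cite[\S27]{GGP} relates the height of this cycle to central derivatives of Rankin--Selberg $L$-functions. The case $m=3$ is the Gross--Zagier formula, and the case $m=4$ concerns triple product $L$-functions.

For unitary groups, W.~Zhang \cite{Z1} proposed to approach the conjecture through a relative trace formula (RTF). The local input at places of good reduction is his arithmetic fundamental lemma (AFL), an identity between intersection numbers on Rapoport--Zink spaces and derivatives of orbital integrals. It is now a theorem \cite{Z2,MZ}.

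For orthogonal groups, the local intersection problem was posed by C.~Li and Y.~Zhu \cite{LZhu}. They solved it in the minuscule case for large $p$, and He--Li--Zhu \cite{HLZ} extended this to all odd $p$. Related computations are those of Gross and Keating \cite{Gross,GK} for $m\leq4$, and those of Andreatta--Goren--Howard--Madapusi Pera \cite{AGHM} for CM by maximal orders. To our knowledge, no formula for the general intersection number has been proved or conjectured. One obstacle was the lack of an RTF. Extending work of Krishna \cite{Krishna} for $m=3$, Mao--Wan \cite{MW} have recently constructed one for odd $m$ and proved its fundamental lemma.

We prove the orthogonal AFL for every regular element and both parities of $m$.

\subsection{Orbital Integrals}\label{ss:intro_orb}
Let $p$ be odd, $F=\QQ_p$ and $O=\ZZ_p$. Let $V$ be a quadratic space of dimension $m$ over $F$. A pair $(g,u)\in \mathrm O(V)\times V$ is called \emph{regular} if $F[g]u=V$. In \S\ref{s:inv} we attach to it two coprime polynomials $P,Q\in F[x]$. If they are integral, then the analytic side of the AFL is the finite sum
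\begin{equation}\label{eq:intro_orb}
\Orb(g,u,s)=\sum_{(P,Q)\subseteq J\subseteq O[x]}\omega(J)\,[O[x]:J]^{-s}.
\end{equation}
Otherwise it is $0$. Here $J$ runs through ideals, and $\omega(J)\in\{0\}\cup\pm p^{\ZZ}$ is an explicit weight (Definition \ref{def:orb}). We write $\del(g,u)$ for the derivative at $s=0$.

Let us describe \eqref{eq:intro_orb} as an integral in the setting of \cite{MW}, where $m=2n+1$, $\det g=1$ and $(u,u)=1$. Then $P$ and $Q$ are monic of degree $n$. Let $\widetilde{GL}_n(F)$ be the metaplectic double cover, with the section $\mathbf s$ of \cite{BLS} and the usual splitting over $GL_n(O)$. Let $\cB$ be the genuine $GL_n(O)$-biinvariant function with
$$\cB\big(\mathbf s(\diag(p^{2a_1},\dots,p^{2a_n}))\big)=p^{\sum_i(i-1)a_i},\qquad a_1\geq\dots\geq a_n\geq0,$$
that vanishes over all other double cosets. Up to a power of $|\det|$, it is the spherical Shalika function of the theta representation of $\widetilde{GL}_{2n}$, see \cite{KM}. As in \cite{MW}, put $\sT_h\tilde C=(\det C,\det h)_F\,\tilde h^{-1}\tilde C\tilde h$, where $(\ ,\ )_F$ is the Hilbert symbol.

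Up to conjugation, there is a unique triple of a matrix $A$, a column $\mathbf c$ and a row $\mathbf r$ such that $A$ and $A+\mathbf{cr}$ have characteristic polynomials $P$ and $Q$. Put $B=A+\mathbf{cr}-1$. We choose the triple such that $\mathbf r,\mathbf rA,\dots,\mathbf rA^{n-1}$ is a basis of $O^n$, and we choose lifts with $\cB(\tilde A),\cB(\tilde B)\geq0$. By Proposition \ref{prop:metaplectic},
\begin{equation}\label{eq:intro_meta}
\Orb(g,u,s)=\int_{GL_n(F)}\cB(\sT_h\tilde A)\,\cB(\sT_h\tilde B)\,1_{O^n}(h^{-1}\mathbf c)\,1_{O^n}(\mathbf rh)\,|\det h|^s\,dh .
\end{equation}
The data $(A,\mathbf c,\mathbf r)$ and the weights are those of the linear side of the Mao--Wan RTF. Our choices of representative and lifts serve as transfer factor. Other choices multiply \eqref{eq:intro_meta} by an element of $\pm p^{\ZZ s}$, and we do not compare ours with the normalization of \cite{MW}.

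\subsection{The Arithmetic Fundamental Lemma}
Let $\VV$ be a quadratic space of dimension $m\geq2$ whose discriminant has even valuation, but which has no self-dual lattice. Put $W=W(\overline{\mathbb F}_p)$. Let $\cN$ be the basic Rapoport--Zink space for $SO_m$ at hyperspecial level whose space of special quasi-endomorphisms is $\VV$. It is the quotient by $p^\ZZ$ of the $GSpin$ space of \cite{HP}, and it has two connected components. The group $\mathrm O(\VV)$ acts on $\cN$, and each $0\neq u\in\VV$ defines a special divisor $\cZ(u)$. For a regular pair $(g,u)$, set
\begin{equation}\label{eq:def_int}
\Int(g,u)=\chi\big(\cN\times_W\cN,\ \cO_{\mathrm{graph}(g)}\Lt\cO_{\Delta(\cZ(u))}\big),
\end{equation}
where $\Delta$ is the diagonal map. If $(u,u)$ is a unit, then $\cZ(u)$ is the Rapoport--Zink space $\cN^\flat$ of $u^\perp$. In this case \eqref{eq:def_int} is the intersection number of the diagonal cycle in $\cN^\flat\times_W\cN$ with its $(1\times g)$-translate, which is the quantity of \cite{LZhu}.

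\begin{thm}[Orthogonal AFL]\label{thm:main}
Let $p$ be odd and $m\geq2$. For every regular pair $(g,u)\in \mathrm O(\VV)\times\VV$,
$$\Orb(g,u,0)=0\qquad\text{and}\qquad 2\,\del(g,u)=\Int(g,u)\log p .$$
\end{thm}

The proof uses the fundamental lemma, which is due to Mao--Wan in the setting of \eqref{eq:intro_meta} for $p>3$. We need it for all regular pairs and include a proof (Corollary \ref{cor:FL}). No result of \cite{MW} is assumed.

\subsection{Key Aspects}
As in \cite{Z2}, \cite{BP} and \cite{MW}, we argue by induction on $m$. The induction hypothesis settles the case in which $(u,u)$ is a unit, and an uncertainty principle for the Fourier transform in $u$ settles the rest. Our main task is to compute the Fourier transforms of both sides.
\begin{enumerate}
\item On the analytic side, we prove a functional equation for all $s$ (Theorem \ref{thm:analytic}). It follows from a self-duality of the weights on finite abelian $p$-groups (Proposition \ref{prop:finite}). The corresponding step in \cite{MW} uses the Fourier--Jacobi quotient of the theta representation.
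\item On the geometric side, the derived fixed locus of $g$ is a $1$-cycle. Its vertical part is covered by the local modularity theorem of Li--Zhang \cite{LZ}. Its horizontal part consists of points with CM by arbitrary orders. In the unitary case, \cite{Z2} handles these globally, through the modularity of generating series of divisors. We use the following local formula instead.
\end{enumerate}

\begin{thm}[see Theorem \ref{thm:CM}]
Let $z$ be a fixed point in characteristic $0$ of an element $g$ with distinct eigenvalues. Let $\phi_z(u)$ be the valuation at $z$ of a local equation for $\cZ(u)$. Then $\phi_z+\widehat{\phi_z}$ is an explicit integral $\Phi_z$ over the Tate module of $z$, and $\phi_z=\max\{\Phi_z-r_z,0\}$ for a constant $r_z$.
\end{thm}

To prove it, we add a hyperbolic plane to $\VV$ and map the generic fiber of a one-dimensional $p$-divisible group to the larger Rapoport--Zink space. This curve is a mixed characteristic relative of the twistor lines of supersingular K3 surfaces \cite{BL}. The integral $\Phi_z$ arises in the same way as Q.~Li's formula for CM cycles on Lubin--Tate spaces \cite{Li}.

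\subsection{Open Directions}
We only treat $F=\QQ_p$ with $p$ odd, and the unit element of the Hecke algebra. Other $p$-adic fields would require the facts of \S\ref{ss:moduli} for relative Rapoport--Zink spaces. A global height formula would also require identities at the archimedean place and at places of bad reduction.

\subsection{Layout of the paper}
Part 1 defines the two sides and shows that both descend from dimension $m$ to $m-1$ when $(u,u)$ is a unit. Part 2 computes the Fourier transform of the orbital integrals. Part 3 does the same for the intersection numbers and proves Theorem \ref{thm:main}.

\part{The two sides of the AFL}

\section{Invariants}\label{s:inv}
We write $v$ for the valuation with $v(p)=1$. Put $\cR=O[x]$ and $y_\alpha=x-\alpha$ for $\alpha\in\{0,1\}$.

Let $(g,u)$ be a regular pair in a quadratic space $V$ of dimension $m\geq0$. Set
$$\sa=(2+g+g^{-1})/4,\qquad \Sigma=\{\alpha\in\{0,1\}\mid 2\alpha-1\text{ is an eigenvalue of }g\}.$$
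Since $g$ is cyclic and orthogonal, an eigenvalue $\pm1$ has a single Jordan block, of odd size. Thus $\Sigma$ is determined by $m$ and $\det g$. The minimal polynomial of $\sa$ has the form $D=P\prod_{\alpha\in\Sigma}y_\alpha$, where $m=2\deg P+\#\Sigma$ and $P(\alpha)\neq0$ for $\alpha\notin\Sigma$. Define $Q\in F[x]$ by
\begin{equation}\label{eq:Q}
\big((x-\sa)^{-1}u,u\big)=Q/D .
\end{equation}
The space $V$ is the orthogonal sum of $F[\sa]u$ and $(g-g^{-1})F[\sa]u$. Hence $F[\sa]u$ is non-degenerate of dimension $\deg D$, so $Q$ is prime to $D$. We call $(\Sigma,P,Q)$ the \emph{invariant} of $(g,u)$. We put
$$P_\alpha=Q\ \text{ if }\alpha\in\Sigma,\qquad P_\alpha=P\ \text{ if }\alpha\notin\Sigma .$$
In both cases $P_\alpha(\alpha)\neq0$.

The next construction is a step of the Schur algorithm. It replaces the relative Cayley map of \cite[\S4]{Z2}. Assume that $(u,u)\neq0$ and $d:=(gu,u)/(u,u)\neq1$. Let $\rho_w$ be the reflection in $w=gu-u$. Then $\rho_wg$ fixes $u$, and we define
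\begin{equation}\label{eq:flat}
V^\flat=u^\perp,\qquad g^\flat=\rho_wg|_{V^\flat},\qquad u^\flat=gu-du .
\end{equation}

\begin{lem}\label{lem:schur}
The pair $(g^\flat,u^\flat)$ is regular, and $\Sigma^\flat$ is the symmetric difference of $\Sigma$ and $\{0\}$. Put $\sigma_\alpha=1_\Sigma(\alpha)$. If $(u,u)=1$, then
$$P^\flat=\tfrac{2}{1-d}\big(y_0^{\sigma_0}P-y_1^{1-\sigma_1}Q\big),\qquad Q^\flat=2(1-d)\big(y_0^{1-\sigma_0}Q-y_1^{\sigma_1}P\big).$$
\end{lem}
\begin{proof}
The space $Fu+F[g^\flat]u^\flat$ contains $w$ and is stable under $\rho_wg$. So it is $g$-stable and equals $V$. The claim on $\Sigma^\flat$ follows from $\det g^\flat=-\det g$.

Write $x=(2+t+t^{-1})/4$. The functions $\zeta_0=(t^{-1/2}+t^{1/2})/2$ and $\zeta_1=(t^{-1/2}-t^{1/2})/2$ satisfy $\zeta_\alpha^2=y_\alpha$. Put $\chi=(4t)^{-m/2}\det(1-tg)$ and $\cF_{g,u}=(\frac{1+tg}{1-tg}u,u)=\zeta_0\zeta_1Q/D$. Then
\begin{equation}\label{eq:chi}
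\chi=P\prod_{\alpha\in\Sigma}\zeta_\alpha,\qquad \chi\cF_{g,u}=Q\prod_{\alpha\notin\Sigma}\zeta_\alpha .
\end{equation}
Abbreviate $\cF=\cF_{g,u}$. We have $(w,w)=2(1-d)$ and $\cF_{g,w}=4\zeta_1(\zeta_0-\zeta_1\cF)$. As $\rho_wg-g$ has rank one, $\det(1-t\rho_wg)=\det(1-tg)\,\cF_{g,w}/(w,w)$. The same formula with $g$ and $\rho_wg$ interchanged gives $\cF_{g,w}\cF_{\rho_wg,w}=(w,w)^2$. Finally, $w=u^\flat-(1-d)u$ shows that $\cF_{\rho_wg,w}=\cF^\flat+(1-d)^2\zeta_0/\zeta_1$. Using $\zeta_0^2-\zeta_1^2=1$, we obtain
$$\chi^\flat=\tfrac2{1-d}(\zeta_0-\zeta_1\cF)\chi,\qquad \chi^\flat\cF^\flat=2(1-d)(\zeta_0\cF-\zeta_1)\chi .$$
Now apply \eqref{eq:chi} to both pairs.
\end{proof}

\section{Orbital Integrals}

\subsection{Orientations}
For $a\in F^\times$, let $\eta(a)$ be the Legendre symbol of $p^{-v(a)}a$. Put $\eps=\eta(-1)$.

Let $M$ be a finite $O$-module, of length $\ell(M)$. An \emph{orientation} of $M$ is a generator, up to squares, of the $\mathbb F_p$-line $\bigotimes_i\det(p^iM/p^{i+1}M)$. So $M$ has two orientations $\pm o$, even if $M=0$. We use two standard properties of the determinant of finite length modules. First, orientations $o''$ of $M/M'$ and $o'$ of $M'$ concatenate to an orientation $(o'',o')$ of $M$, and this is associative. Second, on $M_1\oplus M_2$ we have $(o_1,o_2)=\eps^{\ell(M_1)\ell(M_2)}(o_2,o_1)$.

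A sequence $(a_1,\dots,a_\ell)$ whose tails generate a composition series thus defines an orientation. We write $[a]_k=(a,pa,\dots,p^{k-1}a)$. Suppose that $M=\bigoplus M_j$ with $M_j$ free over $O/p^{\mu_j}$ and the $\mu_j$ distinct. An automorphism with diagonal blocks $A_j$ then multiplies orientations by
\begin{equation}\label{eq:aut}
\textstyle\prod_j\eta(\det A_j)^{\mu_j}.
\end{equation}

\begin{defn}
We call $M$ \emph{even} if $M=\bigoplus_i (O/p^{2a_i})e_i$ with $a_1\geq a_2\geq\cdots$. Its \emph{canonical orientation} is $([e_1]_{2a_1},[e_2]_{2a_2},\dots)$, which is independent of choices by \eqref{eq:aut}. We put
$$\cW(M,o)=\pm p^{\sum_i ia_i},$$
with sign $+$ if and only if $o$ is canonical. If $M$ is not even, we put $\cW(M,o)=0$.
\end{defn}

Let $y$ be an automorphism of an $F$-vector space, and let $\Lambda'\subseteq\Lambda$ be $y$-stable lattices. We \emph{transport} an orientation $o$ of $\Lambda/y\Lambda$ to an orientation $o'$ of $\Lambda'/y\Lambda'$ by requiring
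\begin{equation}\label{eq:transport}
(\mathfrak m,o')=\eps^{\ell(\Lambda/\Lambda')v(\det y)}(o,y\mathfrak m)
\end{equation}
on $\Lambda/y\Lambda'$. Here $\mathfrak m$ is any orientation of $\Lambda/\Lambda'$. Transport is transitive, so it extends to any two $y$-stable lattices. The following is the construction of the tame symbol from \cite{ACK}.

\begin{lem}\label{lem:hilbert}
Let $L$ be an \'etale $F$-algebra, let $b,y\in L^\times$, and let $\Lambda\subset L$ be a $y$-stable lattice. Then the transport of $o$ from $\Lambda$ to $b\Lambda$ is $(b,y)_L\cdot bo$, where $(\ ,\ )_L$ is the product of the Hilbert symbols of the factors of $L$.
\end{lem}
\begin{proof}
By transitivity, the ratio of the transport and $bo$ is a character of $b$ that does not depend on $\Lambda$. Take $\Lambda=O_L$. The sign in \eqref{eq:transport} makes transport compatible with direct sums, so we may assume that $L$ is a field. Let $\varpi$ be a uniformizer, $f$ the residue degree, and $\eta_L$ the quadratic character of the residue field. Write $y=c\varpi^j$ with $c$ a unit. For a unit $b$, the ratio is $\eta_L(b)^j$. For $b=\varpi$, it is $\eps^{fj}\eta_L(c)=\eta_L((-1)^jc)$. Both agree with $(b,y)_L$.
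\end{proof}

\subsection{Definition of the Orbital Integrals}
Let $J\subseteq\cR$ be an ideal of finite index. Let $Q\in J$ be any element with $Q(\alpha)\neq0$, and put $\ell=v(Q(\alpha))$. The module $\cR/(y_\alpha J+OQ)$ is an extension of $O/p^\ell$ by $y_\alpha\cR/y_\alpha J$. So $J/(y_\alpha J+OQ)$ has length $\ell$. We define its orientation $o_\alpha(J,Q)$ by
$$(\mathfrak m,o_\alpha(J,Q))=\eps^{\ell(\cR/J)\ell}\,([1]_\ell,y_\alpha\mathfrak m),$$
where $\mathfrak m$ orients $\cR/J$. If $Q$ is monic, this is the transport of $[1]_\ell$ from $\cR/Q$ to $J/Q$. Put
$$\omega_\alpha(J,Q)=|Q(\alpha)|^{1/2}\,\cW\big(J/(y_\alpha J+OQ),\,o_\alpha(J,Q)\big).$$
Both $o_\alpha$ and $\omega_\alpha$ depend on $Q$ only through the ideal $y_\alpha J+OQ$. Moving $[Q]_j$ past $y_\alpha\mathfrak m$ shows that
\begin{equation}\label{eq:scale}
o_\alpha(J,p^jQ)=\eta(Q(\alpha))^j\,\big(o_\alpha(J,Q),[Q]_j\big).
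\end{equation}

\begin{defn}\label{def:orb}
Let $(g,u)$ be regular with invariant $(\Sigma,P,Q)$. If $P,Q\in\cR$, we define
$$\Orb(g,u,s)=\sum_{(P,Q)\subseteq J\subseteq\cR}\omega_0(J,P_0)\,\omega_1(J,P_1)\,[\cR:J]^{-s}.$$
Otherwise we put $\Orb(g,u,s)=0$. We denote by $\Lat(g,u)$ the number of $g$-stable self-dual lattices in $V$ that contain $u$.
\end{defn}

\begin{ex}
Let $V=\VV$ with $m=2$, let $\det g=1$, and let $r=v((u,u))>0$, which is odd. Lemma \ref{lem:hilbert} gives $\Orb(g,u,s)=\sum_{i=0}^r(-p^{-s})^i$. Theorem \ref{thm:main} then says that $\cZ(u)$ has length $(r+1)/2$ on each component of $\cN$. This is Gross's theorem on canonical liftings \cite{Gross}.
\end{ex}

\begin{prop}\label{prop:metaplectic}
If $m=2n+1$, $\det g=1$ and $(u,u)=1$, then \eqref{eq:intro_meta} holds, where $GL_n(O)$ has volume $1$.
\end{prop}
\begin{proof}
Here $\Sigma=\{1\}$. Both sides vanish unless $P,Q\in\cR$ and $v(P(0))$, $v(Q(1))$ are even, so we assume this. Identify $O^n$ with the polynomials in $\cR$ of degree $<n$. Let $A$ be multiplication by $x$ modulo $P$, let $\mathbf r$ be the coefficient of $x^{n-1}$, and let $\mathbf c=P-Q$. Then $B$ is multiplication by $x-1$ modulo $Q$. The map $J\mapsto J\cap O^n$ identifies the ideals $J\supseteq(P,Q)$ with the $A$-stable lattices $hO^n$ such that $h^{-1}\mathbf c$ and $\mathbf rh$ are integral. It remains to identify $\sT_h$ with transport, compatibly with canonical orientations.

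The pairs $(C,o)$, with $o$ an orientation of the virtual module $O^n/CO^n$, form a double cover $\widehat G$ of $GL_n(F)$ with product $(CC',(o,Co'))$. Restrict both covers to the elements with $v(\det C)$ even. By \eqref{eq:transport}, conjugation by $h$ in $\widehat G$ is then transport to $hO^n$ followed by $h^{-1}$. For diagonal $C$ and $h$, it is the sign $\prod_i(C_i,h_i)_F$ by Lemma \ref{lem:hilbert}. The same holds for $\sT_h$ by the torus formula of \cite{BLS}.

In particular $\widehat G$ does not split over $SL_n(F)$ for $n\geq2$, since a splitting would be conjugation invariant. So both restricted covers are semi-direct products of the metaplectic cover of $SL_n(F)$ with the group of all $\diag(c,1,\dots,1)$, $v(c)$ even. Identify them compatibly with the splittings over $GL_n(O)$, and such that the canonical orientation of $\diag(p^2,1,\dots,1)$ corresponds to $\mathbf s$. Taking products of Weyl conjugates gives the same for all $\diag(p^{2a_i})$. Finally, $\sT_h$ agrees with conjugation in $\widehat G$ for diagonal $h$ and for $h\in GL_n(O)$, hence for all $h$.
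\end{proof}

\subsection{Descent}
\begin{prop}\label{prop:descent_orb}
The functions $\Orb(g,u,s)$ and $\Lat(g,u)$ have the following properties.
\begin{enumerate}
\item They are locally constant in $(g,u)$ and invariant under $g\mapsto-g$.
\item They vanish unless $P\in\cR$ and $(u,u),(gu,u)\in O$.
\item If $(u,u)$ and $1-d$ are units, then they take the same values on $(g,u)$ and $(g^\flat,u^\flat)$.
\end{enumerate}
\end{prop}
\begin{proof}
For $\Lat$, (1) and (2) are clear, and (3) follows from the bijection $\Lambda\mapsto\Lambda\cap V^\flat$ because $(w,w)$ is a unit.

Consider $\Orb$. The ideals $(P,Q)$ and $y_\alpha J+OP_\alpha$ have finite index, so they are locally constant in $(P,Q)$. Replacing $g$ by $-g$ amounts to the substitution $x\mapsto1-x$, which takes $y_\alpha$ to $-y_{1-\alpha}$. It interchanges the two weights and multiplies each by $\eps^{\ell(\cR/J)}$. This proves (1). Part (2) follows by expanding \eqref{eq:Q} at infinity.

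For (3), we may scale the form so that $(u,u)=1$. Since $y_0-y_1=1$, Lemma \ref{lem:schur} relates $(P^\flat,Q^\flat)$ to $(P,Q)$ by a matrix in $GL_2(\cR)$. So both pairs are integral or neither is, and they generate the same ideal. If $J$ contains this ideal, then the same formulas show that $P^\flat_\alpha\in O^\times P_\alpha+y_\alpha J$ for $\alpha=0,1$. Hence the weights agree.
\end{proof}

\section{Intersection Numbers}

\subsection{Moduli Spaces}\label{ss:moduli}
Put $k=\overline{\mathbb F}_p$ and $\breve F=W[1/p]$, with Frobenius $\sigma$. Let $C$ be a completed algebraic closure of $\breve F$. Fix a character $\psi$ of $F$ with kernel $O$. On a quadratic space we use the Fourier transform $\widehat\phi(u)=\int\phi(u')\psi(2(u,u'))\,du'$ for the self-dual measure.

For $m=2$, we define $\cN$ as the divisor of a unit vector in the space for $m=3$. It consists of two copies of $\Spf W$. We will use the following known facts.

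\begin{enumerate}[label=(M\arabic*)]
\item (\cite{HP,Shen,PR}) The formal scheme $\cN$ is locally formally of finite type and formally smooth of relative dimension $m-2$ over $W$. The irreducible components of $\cN_\red$ are projective. The space $\cN$ uniformizes the completion of a Shimura variety along its supersingular locus. The group $\mathrm O(\VV)$ acts on it, and each quasi-compact subscheme is fixed pointwise by an open subgroup.

\item (\cite[\S6]{HP}, \cite[Prop.~3.11]{Zhu}) The points of $\cN(k)$ are the \emph{special lattices}, meaning the self-dual lattices $\LL\subset\VV\otimes\breve F$ such that $(\LL+\sigma\LL)/\LL$ has length $1$. They form a family of lattices over the perfection of $\cN_\red$. Put $\Lambda=\LL\cap\VV$ and $\LL^{(i)}=\LL+\dots+\sigma^i\LL$. Then $\Lambda$ is a vertex lattice, that is $p\Lambda^\vee\subseteq\Lambda\subseteq\Lambda^\vee$. The $\LL^{(i)}$ increase in steps of length $1$ until they reach $\LL^{(d)}=\Lambda^\vee\otimes W$ for some $d\geq1$.

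\item (\cite[\S4]{LZ}) For $u\neq0$, $\cZ(u)$ is a Cartier divisor, possibly empty, with $\cZ(u)(k)=\{\LL\ni u\}$ and $g\cZ(u)=\cZ(gu)$. For a non-empty $\cN$-scheme $S$, the $u$ such that $S$ maps to $\cZ(u)$ form an $O$-module on which the quadratic form is integral. For a basis $(u_i)$ of $\VV$, $\bigcap_i\cZ(u_i)$ is a proper scheme over some $W/p^N$. If $(e,e)$ is a unit, then $\cZ(e)$ is the space attached to $e^\perp$, compatibly with special divisors and group actions.

\item (Local modularity, \cite[\S\S6--7]{LZ}) Let $Y\subseteq\cN_\red$ be an integral projective curve. Then $\phi_Y(u)=\deg\cO(\cZ(u))|_Y$ extends to a Schwartz function on $\VV$, and $\widehat{\phi_Y}=-\phi_Y$. (Li--Zhang prove this for the projective lines attached to vertex lattices of type $4$. They also show that these lines span the curve classes on each component of $\cN_\red$.)

\item (\cite[Thm.~1.1]{Shen}, \cite[Lectures 23--24]{SW2}) The generic fiber of $\cN$ is the moduli space of minuscule modifications on the Fargues--Fontaine curve. Let $X$ be the curve for $C$, and let $B_e=\cO(X\setminus\infty)$. Then $\cN(O_C)$ is the set of self-dual $O$-lattices $T\subset\VV\otimes B_e$ such that $T\otimes\cO_X$ is a modification of $\VV\otimes\cO_X$ of type $(1,0,\dots,0,-1)$ at $\infty$. Such a modification is determined by an isotropic line in $\VV\otimes C$, the Hodge line. This defines an equivariant \'etale period map to the quadric. We have $\cZ(u)(O_C)=\{T\ni u\}$, and $u$ is orthogonal to the Hodge line along $\cZ(u)$.

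\item (\cite[Lectures 12--14, 25]{SW2}, \cite{PR}) The specialization $\LL(T)\in\cN(k)$ of $T$ is the crystalline fiber of its Breuil--Kisin--Fargues module. To make this explicit, cut the analytic locus $\cY$ of $\operatorname{Spa}A_{\inf}$ along a suitable circle $\cY_{[a,a]}$ that avoids the preimage of $\infty$. Let $R_0,R_\infty\subset\cO(\cY_{[a,a]})$ be the rings of functions on $\cY_{[0,a]}$ and $\cY_{[a,\infty]}$. Then $R_0\cap R_\infty=A_{\inf}$, and $\LL(T)$ is the image of
$$M(T)=(T\otimes R_0)\cap(\VV\otimes R_\infty)$$
under the evaluation map $R_\infty\to\breve F$.
\end{enumerate}

By (M5) and formal smoothness, $-1$ acts trivially on $\cN$. For the same reason, the reflection $\rho_w$ acts trivially on $\cZ(w)$ if $(w,w)$ is a unit.

\subsection{Descent}
Let $(g,u)$ be regular. The intersection in \eqref{eq:def_int} is $\cZ(u)\cap\cN^g$. It is contained in the proper scheme $Z_{g,u}=\bigcap_{0\leq i<m}\cZ(g^iu)$, so $\Int(g,u)$ is defined.

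We will use the usual normal cone formula. Let $S\to\cN\times_W\cN$ be a morphism of locally noetherian formal schemes, and assume that the preimage $Y=V(\mathcal I)$ of the diagonal is quasi-compact. The surjection $\Omega^1_{\cN/W}|_Y\to\mathcal I/\mathcal I^2$ embeds the normal cone $\mathcal C$ of $Y$ into the tangent bundle of $\cN$ over $Y$. The spectral sequence of the $\mathcal I$-adic filtration gives
\begin{equation}\label{eq:cone}
[\cO_S\Lt\cO_{\Delta(\cN)}]=0^*[\cO_{\mathcal C}]
\end{equation}
in the Grothendieck group of coherent sheaves on $Y$. Here $0$ is the zero section.

\begin{prop}\label{prop:descent_int}
The function $\Int(g,u)$ is locally constant in $g$ and invariant under $g\mapsto-g$. It also has properties (2) and (3) of Proposition \ref{prop:descent_orb}.
\end{prop}
\begin{proof}
Local constancy is a case of \cite{Mih}, but there is a short direct argument. If $g'$ is close to $g$, then $Z_{g',u}=Z_{g,u}$. By (M1), we may assume that $g$ and $g'$ agree on the first infinitesimal neighborhood of this scheme. The maps $(1,g)$ and $(1,g')$ on $S=\cZ(u)$ then yield the same $Y$ and the same embedded cone. Now apply \eqref{eq:cone}.

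The sign invariance and (2) follow from \S\ref{ss:moduli}. For (3), put $\cN^\flat=\cZ(u)$. The second projection identifies $\mathrm{graph}(g)\cap(\cN^\flat\times\cN^\flat)$ with $\cZ(u)\cap\cZ(gu)$, which is the divisor $\cZ(u^\flat)$ of $\cN^\flat$. This intersection has the expected codimension, so it has no higher Tor terms. It lies in $\cZ(w)$, on which $\rho_w$ is trivial. Hence $g^{-1}$ and $(g^\flat)^{-1}$ agree on it. The derived restriction of $\cO_{\mathrm{graph}(g)}$ to $\cN^\flat\times\cN^\flat$ is therefore $\cO_{\mathrm{graph}(g^\flat)}\Lt\mathrm{pr}_2^*\cO_{\cZ(u^\flat)}$. Restricting further to the diagonal gives (3).
\end{proof}

\part{Fourier transform of orbital integrals}

\section{Main Results}\label{s:main_analytic}
We now fix an element $g$ with distinct eigenvalues and vary both $u$ and the quadratic form. More precisely, fix $\Sigma$ and a monic $P\in\cR$ such that $D=P\prod_{\alpha\in\Sigma}y_\alpha$ is separable of positive degree. Also fix square classes $c_\alpha\subset F^\times$ for $\alpha\in\Sigma$. Put
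$$L=F[x]/P=\textstyle\prod_iL_i,\qquad K=L[g]/(g^2-(4x-2)g+1)=\prod_iK_i,\qquad L^\sharp=F[x]/D=L\times F^\Sigma .$$
The $L_i$ are fields, and $K_i/L_i$ is \'etale quadratic. Elements of $L^\sharp$ are written $b=(b_L,(b_\alpha))$. Let $\cX$ be the set of $Q\in L^{\sharp,\times}$ with $Q(\alpha)\in c_\alpha$ for $\alpha\in\Sigma$. We endow it with the measure
$$d\mu=\textstyle\prod_{\alpha\in\Sigma}|Q(\alpha)|^{-1/2}\,dQ,$$
where $dQ$ gives $\cR/D$ volume $1$. We also use the coordinate $\xi=Q/\dot D$, where $\dot D$ is the derivative of $D$.

Each $\xi\in\cX$ defines a quadratic space $V=K\times F^\Sigma$ with form $(u,u)=\tr_{L^\sharp/F}\xi(u)$, where $\xi(u)=\xi u\bar u$. It carries the isometry $g$, acting by $2\alpha-1$ on the $\alpha$-th line. The pair $(g,u)$ is regular if and only if $u$ is invertible, and its invariant is then the point $\xi(u)\in\cX$. Every regular pair with $m\geq1$, $P\in\cR$ and distinct eigenvalues arises in this way. We thus view $\Orb_s=\Orb(-,s)$ and $\Lat$ as functions on $\cX$. The space $\cX$ is the disjoint union of the finitely many images $\cX_V=\{\xi(u)\}$.

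The centralizer of $g$ is $\TT=\{t\mid t\bar t=1\}$. Fix a torsion-free discrete cocompact subgroup $\Gamma\subset\TT$, and give $\Gamma\backslash\TT$ volume $1$. Let $V_{\mathrm{sp}}\subseteq V$ be the sum of the split $K_i$. We call a function on $V$ \emph{admissible} if it lies in the algebraic tensor product $L^2(V_{\mathrm{sp}}^\perp)\otimes C_c^\infty(V_{\mathrm{sp}})$. For such $\phi$, define
$$\phi^\natural(\xi(u))=\int_\TT\phi(tu)\,dt$$
and extend by zero outside $\cX_V$. The split factors only cause logarithmic singularities, so $\phi^\natural\in L^2(\cX)$.

For $\Psi\in L^2(\cX)$, consider the distribution $\Psi^\dagger(b)=\int\Psi(\xi)\psi(\tr b\xi)\,d\mu$ on $L^{\sharp,\times}$. It determines $\Psi$. This can be checked factor by factor, and for $\alpha\in\Sigma$ it holds because a constant supported in one square class is zero. Let $\gamma(V)$ denote the Weil index of $\psi((u,u))$, and $\gamma(a)$ that of $\psi(at^2)$. Put
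\begin{equation}\label{eq:j}
\mathsf j(b)=(b_L,y_0y_1)_L\,|b_L|_L^{-1}\prod_{\alpha\in\Sigma}\frac{\gamma(b_\alpha\xi_\alpha)}{\gamma(\xi_\alpha)}|b_\alpha|^{-1/2},
\end{equation}
which is independent of $\xi\in\cX$. Finally, let $\sv_i$ be the unbounded operator in the variable $\xi_i\in L_i$ that multiplies $\Psi^\dagger$ by $v(N_{L_i/F}b_i)$. Put $\sv=\sum_i\sv_i$.

\begin{lem}\label{lem:F}
There is a unitary operator $\sF$ on $L^2(\cX)$ with $(\sF\Psi)^\dagger(b)=\mathsf j(b)\Psi^\dagger(-1/b)$. It has the following properties.
\begin{enumerate}
\item It preserves each $L^2(\cX_V)$, and $\sF\phi^\natural=\gamma(V)^{-1}(\widehat\phi\,)^\natural$ for admissible $\phi$.
\item If $\sF\Psi=\Psi$ and $\Psi$ is supported on $\{\tr\xi\in pO\}$, then $\Psi=0$.
\item We have $\sF\sv_i=-\sv_i\sF$. Assume that $K_i$ is a field, and let $\Psi$ be the function on $L_i$ obtained by averaging a Schwartz function on a hermitian $K_i$-line. On the norm class not represented by that line,
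\begin{equation}\label{eq:kernel}
\sv_i\Psi(\xi)=[L_i:F]\int_{L_i}\frac{\Psi(\xi')}{|\xi-\xi'|_{L_i}}\,d\xi' .
\end{equation}
Here $d\xi'$ is normalized such that $L_i^\times/p^\ZZ$ has volume $1$ for $d\xi'/|\xi'|_{L_i}$.
\end{enumerate}
\end{lem}
\begin{proof}
The space $L^2(\cX)$ is the tensor product of the $L^2(L_i)$ and of the spaces of even $L^2$-functions on the quadratic lines $\langle\xi_\alpha\rangle$. Through $\dagger$, the former carry unitary principal series representations of $SL_2(L_i)$. The latter carry even Weil representations. We obtain a projective representation of $SL_2(F)$ in which the upper unipotent elements act by $\psi(t\tr\xi)$, $t\in F$. The operator $\sF$ is the action of the Weyl element, normalized as $\gamma(\xi_\alpha)^{-1}$ times the Fourier transform on $\langle\xi_\alpha\rangle$.

For a Schwartz function $\phi$, the function $(\phi^\natural)^\dagger(b)$ is a fixed multiple of $I_\phi(b)=\int\phi(u)\psi((bu,u))\,du$. Weil's formula for the Fourier transform of a quadratic character reads $I_{\widehat\phi}(b)=\gamma(V)\,\mathsf j(b)\,I_\phi(-1/b)$. It applies to each summand of $V$ as well. This gives the stated formula for $\sF$ and, by continuity, (1).

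In (2), $\Psi$ is fixed by the Weyl element and by the unipotent elements with $t\in p^{-1}O$. These generate $SL_2(F)$. So $\Psi$ is an eigenfunction of all $\psi(t\tr\xi)$, and hence supported on a null set.

The first claim in (3) is clear. The function $\Psi^\dagger$ is bounded and $O(|b|_{L_i}^{-1})$, so $\sv_i\Psi$ is defined. Let $f$ be the residue degree of $L_i$. At $\xi\neq0$, the convolution kernel of $\sv_i$ is $f\sum_{\mathfrak a\ni\xi}\mathrm{vol}(\mathfrak a)^{-1}$, the sum being over fractional ideals. This is a multiple of $|\xi|_{L_i}^{-1}$ with integral $f$ over each coset of $O_{L_i}^\times$, which gives \eqref{eq:kernel}.
\end{proof}

\begin{thm}\label{thm:analytic}
For $\operatorname{Re}s>-1/2$, the function $\Orb_s$ lies in $L^1(\cX)\cap L^2(\cX)$, depends holomorphically on $s$, and satisfies
$$\mathsf j(b)\Orb_s^\dagger(-1/b)=|b_L|_L^s\Orb_s^\dagger(b).$$
In particular,
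\begin{equation}\label{eq:analytic}
\sF\Orb_0=\Orb_0\qquad\text{and}\qquad(1-\sF)\,\del=\log p\cdot\sv\Orb_0 .
\end{equation}
\end{thm}

The proof occupies the next two sections. We first record a consequence.

\begin{cor}[Fundamental lemma, cf.\ \cite{MW}]\label{cor:FL}
For every regular pair, $\Orb(g,u,0)=\Lat(g,u)$.
\end{cor}
\begin{proof}
We use induction on $m$. Both sides are $1$ for $m=0$. For $d\in O$, one of $1\pm d$ is a unit. So Proposition \ref{prop:descent_orb} and the induction hypothesis prove the claim whenever $(u,u)\notin pO$.

By local constancy, we may assume that we are in the setting of this section. The conjugacy class of $g$ is closed, so each $V$ has finitely many $g$-stable vertex lattices modulo $\Gamma$. Hence $\Lat$ is a finite sum of functions $1_\Lambda^\natural$ with $\Lambda$ self-dual. These are fixed by $\sF$, because $\widehat{1_\Lambda}=1_\Lambda$ and $\gamma(V)=1$. Now apply Lemma \ref{lem:F} (2) to $\Orb_0-\Lat$.
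\end{proof}

\section{Finite Modules}
Let $\fg=p^{-1/2}\sum_{a\in\mathbb F_p^\times}\eta(a)\psi(a/p)$. Then $\fg^2=\eps$ and
\begin{equation}\label{eq:weil}
\gamma(a)=\eta(a)^{v(a)}\,\fg^{v(a)^2}.
\end{equation}
Let $(N,o)$ be an oriented finite $O$-module. For $a\in N$ of order $p^k$, orient $N/Oa$ by $o=(o_a,[a]_k)$. For $\beta:N\to F/O$ of order $p^k$, orient $\ker\beta$ by $o=(\beta^{-1}[p^{-k}]_k,o_\beta)$.

\begin{prop}\label{prop:finite}
For every $\beta$,
$$|N|^{-1/2}\sum_{a\in N}\cW(N/Oa,o_a)\,\psi(\beta(a))=\fg^{\ell(N)^2}\,\cW(\ker\beta,o_\beta).$$
\end{prop}
\begin{proof}
Put $f(a)=\cW(N/Oa,o_a)$. Write $N=\bigoplus_{j=1}^rN_j$ with $N_j=(O/p^{\mu_j})^{m_j}$ and $0=\mu_0<\mu_1<\dots<\mu_r$. Let $e_j$ be the first basis vector of $N_j$, and let $N''$ be the span of the remaining basis vectors.

\emph{Step 1: Orbits.} We recall the classical description of the $\operatorname{Aut}(N)$-orbits in $N$, see \cite{DP}. Define $0\leq\rho_j\leq\mu_j$ by $\operatorname{End}(N)a=\bigoplus p^{\rho_j}N_j$, and put $\rho_0=0$. The numbers
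$$\kappa_j=\mu_{j-1}+\rho_j-\rho_{j-1}$$
range freely over the intervals $[\mu_{j-1},\mu_j]$ and determine the orbit. Call $j$ a \emph{corner} if $\kappa_j<\mu_j<\kappa_{j+1}$, where $\kappa_{r+1}=\infty$. The orbit consists of the $(a_j)\in\bigoplus p^{\rho_j}N_j$ with $a_j\notin p^{\rho_j+1}N_j$ at every corner. It contains $a_\rho=\sum p^{\rho_j}e_j$.

Put $f_j=\sum_{l\geq j}p^{\rho_l-\rho_j}e_l$. Then $p^{\kappa_j}f_j=p^{\mu_{j-1}-\rho_{j-1}}a_\rho$ and
$$N/Oa_\rho=N''\oplus\textstyle\bigoplus_j(O/p^{\kappa_j})f_j .$$
If $N''$ is not even, then $f=0$. The right hand side vanishes too, because $\ker\beta$ is dual to a quotient of $N^\vee\cong N$ by one element. So assume that $N''$ is even. In particular $m_j=1$ for odd $\mu_j$. We may take $o=([e_1]_{\mu_1},\dots,[e_r]_{\mu_r},o'')$ with $o''$ canonical.

\emph{Step 2: Values.} The function $f$ vanishes unless all $\kappa_j$ are even, which we now assume. Every $j$ with $\mu_j$ odd is then a corner. Replacing each $e_j$ by $f_j$ does not change $o$. The sequence $[f_j]_{\mu_j}$ consists of $[f_j]_{\kappa_j}$ followed by a segment of $(a_\rho,pa_\rho,\dots)$. Move the blocks $[f_j]_{\kappa_j}$ to the front by adjacent transpositions. At each stage, $p$ times any member is zero or a later member. So each stage defines an orientation, and each transposition contributes $\eps$. As the blocks have even length, $o_{a_\rho}$ is canonical.

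For an even module, $|\cW|=\prod_ip^{d_i/2}$, where $d_i$ is the sum of the $i$ smallest exponents. Together with \eqref{eq:aut}, this gives on the whole orbit
$$f(a)=c\,p^{\sum m_j\rho_j/2}\prod_{\mu_j\text{ odd}}\eta(a_j),$$
with a constant $c>0$ that only depends on $N$.

\emph{Step 3: Fourier transform.} Define functions on $N_j$ by
$$h^0_\rho=p^{m_j\rho/2}\,1_{p^\rho N_j},\qquad h^2_\rho=-p^{m_j\rho/2}\,1_{p^{\rho+1}N_j}\qquad(\mu_j\text{ even}),$$
$$h^1_\rho=p^{\rho/2}\,\eta\cdot1_{p^\rho N_j\setminus p^{\rho+1}N_j}\qquad(\mu_j\text{ odd}).$$
Expanding the conditions at the corners yields
$$f=c\sum_{\delta}\sum_\kappa\ \bigotimes_jh^{\delta_j}_{\rho_j}.$$
Here $\delta_0=0$, $\delta_j=1$ for odd $\mu_j$, and $\delta_j\in\{0,2\}$ otherwise. Each $\kappa_j$ runs through the even integers in $[\mu_{j-1}+\delta_{j-1},\,\mu_j-\delta_j]$.

Identify $N_j$ with its dual by $p^{-\mu_j}$ times the standard pairing. The unitary Fourier transform of $h^\delta_\rho$ is $h^\delta_{\mu_j-\rho-\delta}$, multiplied by $\fg$ if $\delta=1$. The substitution $\rho_j\mapsto\mu_j-\rho_j-\delta_j$ reflects each $\kappa_j$ in its interval, whose endpoints are even. Hence the transform of $f$ is $\fg^tf$, where $t$ is the number of odd $\mu_j$.

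Duality takes a sequence defining an orientation to the reversed dual sequence. It respects concatenation, with the order reversed, and canonical orientations. It takes $[\beta]_k$ to $\beta^{-1}[p^{-k}]_k$, and $o$ to $\eps^{t(t-1)/2}o$. Therefore $f(\beta)=\eps^{t(t-1)/2}\cW(\ker\beta,o_\beta)$. Finally, $\fg^t\eps^{t(t-1)/2}=\fg^{t^2}=\fg^{\ell(N)^2}$.
\end{proof}

\section{The Functional Equation}
This section proves Theorem \ref{thm:analytic}.

\subsection{Reduction to a Single Ideal}
For an ideal $J\ni P$ of finite index, put $\Psi_J(Q)=1_J(Q)\,\omega_0(J,P_0)\,\omega_1(J,P_1)$. Then
$$\Orb_s=\textstyle\sum_J[\cR:J]^{-s}\,\Psi_J .$$
The $O$-module $N_\alpha=J/y_\alpha J$ has rank $1$. Its torsion is the kernel of $y_\alpha$ on $\cR/J$, which has order at most $|P(\alpha)|^{-1}$. So the weights are bounded independently of $J$ and $Q$. The values $Q(\alpha)$, $Q\in J$, fill an ideal containing $P(\alpha)$, so the support of $\Psi_J$ has measure $O([\cR:J]^{-1})$. The number of ideals of colength $\ell$ in the order $\cR/P$ grows polynomially in $\ell$. The series hence converges in $L^1\cap L^2$, locally uniformly for $\operatorname{Re}s>-1/2$.

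Fix $b\in L^{\sharp,\times}$ and put $y_\Sigma=\prod_{\alpha\in\Sigma}y_\alpha$. The measure $\Psi_Jd\mu$ is invariant under translation by $y_\Sigma J$. Moreover, $\cR/P$ is self-dual for the pairing $\tr_{L/F}(Q_1Q_2/\dot P)$. So $\Psi_J^\dagger(b)=0$ unless $b_L\cdot(J/P)\subseteq\cR/P$. In that case, define $J'\ni P$ by $J'/P=b_L\cdot(J/P)$. This matches the ideals that contribute for $b$ with those that contribute for $-1/b$, and $[\cR:J']^{-1}=|b_L|_L[\cR:J]^{-1}$. It thus suffices to prove
\begin{equation}\label{eq:term}
\mathsf j(b)\,\Psi_{J'}^\dagger(-1/b)=\Psi_J^\dagger(b).
\end{equation}

We have $J/y_\Sigma J=\bigoplus_{\alpha\in\Sigma}N_\alpha$. Let $\beta_\alpha:N_\alpha\to F/O$ be the components of $Q\mapsto\tr(bQ/\dot D)$. Then
$$\Psi_J^\dagger(b)=[\cR:J]^{-1}\prod_{\alpha\notin\Sigma}\omega_\alpha(J,P)\prod_{\alpha\in\Sigma}G_\alpha,\qquad G_\alpha=\int_{Q\in N_\alpha,\ Q(\alpha)\in c_\alpha}\frac{\omega_\alpha(J,Q)}{|Q(\alpha)|^{1/2}}\,\psi(\beta_\alpha(Q))\,dQ,$$
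where $N_\alpha$ has volume $1$. We denote the same objects for $(J',-1/b)$ with a prime. Lemma \ref{lem:hilbert} gives $\omega_\alpha(J',P)=(b_L,y_\alpha)_L\,\omega_\alpha(J,P)$. So \eqref{eq:term} follows from \eqref{eq:j} and the next proposition.

\subsection{The Eigenvalues $\pm1$}
\begin{prop}
For $\alpha\in\Sigma$,
$$G'_\alpha=(b_L,y_\alpha)_L\,|b_\alpha|^{1/2}\,\frac{\gamma(\xi_\alpha)}{\gamma(b_\alpha\xi_\alpha)}\,G_\alpha .$$
\end{prop}
\begin{proof}
We drop the index $\alpha$ from $G$, $N$, $\beta$ and $y$. Both sides vanish unless $c_\alpha$ contains a unit $c$. Put $\pi=P(\alpha)$, $\ell=v(\pi)$, $j=v(b_\alpha)$ and $\upsilon=\pi/\dot D(\alpha)\in\{\pm1\}$. Then $\xi_\alpha$ lies in the square class of $c\upsilon\pi$.

\emph{Step 1: Evaluation of $G$.} Orient the module $N^{(i)}=N/Op^iP$, of length $\ell+i$, by $o_\alpha(J,p^iP)$. Let $f_i$ be the function $a\mapsto\cW(N^{(i)}/Oa,o_a)$, pulled back to $N$. For fixed $Q$ with $Q(\alpha)\neq0$ and for large $i$, the class of $p^iP$ is a multiple of $Q$. Then \eqref{eq:scale} gives
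$$f_i(Q)=\eta(Q(\alpha))^{\ell+i}\,|Q(\alpha)|^{-1/2}\,\omega_\alpha(J,Q).$$
All $f_i$ are dominated by a fixed multiple of the integrable function $|Q(\alpha)|^{-1/2}$. On the support of $\omega_\alpha$, the condition $Q(\alpha)\in c_\alpha$ is detected by $\frac12(1+\eta(cQ(\alpha)))$. We may hence apply Proposition \ref{prop:finite} for both parities of $i$ and let $i\to\infty$.

Let $p^k$ be the order of $\beta$. Its kernel $M^{(i)}$ on $N^{(i)}$ has length $\ell+i-k$, so only $i\equiv k+\ell$ mod $2$ contributes. We obtain
\begin{equation}\label{eq:G}
G=\tfrac12\,\eta(c)^k\,\fg^{k^2}\lim_{i\equiv k+\ell}p^{-(\ell+i)/2}\,\cW(M^{(i)},o_\beta).
\end{equation}

\emph{Step 2: Comparison of the kernels.} Consider the $\cR$-module
$$\mathcal J=\{(Q,Q')\in J\times J'\mid b_LQ=Q'\text{ in }L\}$$
and put $\widetilde N=\mathcal J/y\mathcal J$. Let $E,E'\in\widetilde N$ be the classes of $(P,0)$ and $(0,P)$. Then $N=\widetilde N/OE'$ and $N'=\widetilde N/OE$. Define
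$$\lambda:\widetilde N\to F,\qquad\lambda(Q,Q')=\big(b_\alpha Q(\alpha)-Q'(\alpha)\big)/\dot D(\alpha).$$
Since $\tr(Q'/\dot D)\in O$ and since $bQ-Q'$ vanishes in $L$, the form $\lambda$ lifts $\beta$. In the same way $\lambda'=\lambda/b_\alpha$ lifts $\beta'$. Both $\lambda(E')=-\upsilon$ and $\lambda'(E)=\upsilon$ are units. So $\lambda(\widetilde N)=p^{-k}O$ and $k'=k+j$. Moreover, $\ker\lambda$ maps isomorphically onto both $\ker\beta$ and $\ker\beta'$.

Let $i\equiv k+\ell$ be large and put $i'=i+j$. Both $M^{(i)}$ and $M'^{(i')}$ are identified with
$$M=\ker\lambda\,/\,O(p^iE+p^ib_\alpha E').$$
This module sits in an exact sequence
$$0\longrightarrow M\longrightarrow\widetilde N/(Op^iE+Op^{i'}E')\overset{\lambda}{\longrightarrow}p^{-k}O/p^{i'}O\longrightarrow0 .$$

\emph{Step 3: Comparison of the orientations.} Put $o=o_\alpha(J,P)$ and $o'=o_\alpha(J',P)$. Both orient $\widetilde N/(OE+OE')$, and $o'=(b_L,y)_L\,o$ by Lemma \ref{lem:hilbert}. By \eqref{eq:scale}, the orientation of $N^{(i)}$ is $\eta(\pi)^i(o,[E]_i)$, and similarly for $N'^{(i')}$. Put $\mathfrak n=\lambda^{-1}[p^{-k}]_{k+i'}$. Since $M$ has even length, we have on the middle term of the sequence
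\begin{align*}
\eta(\pi)^i\,(o,[E]_i,[E']_{i'})&=\eta(-\upsilon)^{i'}\,(\mathfrak n,o_\beta),\\
\eta(\pi)^{i'}(o',[E']_{i'},[E]_i)&=\eta(\upsilon)^i\,\eta(b_\alpha)^{k+i'}(\mathfrak n,o_{\beta'}).
\end{align*}
The factor $\eta(b_\alpha)^{k+i'}$ comes from replacing $\lambda'$ by $\lambda$. Interchanging $[E]_i$ and $[E']_{i'}$ contributes $\eps^{ii'}$. Thus
$$o_{\beta'}=(b_L,y)_L\,\eta(\upsilon\pi)^j\,\eta(b_\alpha)^{\ell+j}\,\eps^{(i+1)j}\,o_\beta .$$
Substitute this in \eqref{eq:G} and use $\fg^{k'^2-k^2}=\fg^{j^2}\eps^{kj}$. We find
$$G'=(b_L,y)_L\,|b_\alpha|^{1/2}\cdot\eta(c\upsilon\pi)^j\,\eta(b_\alpha)^{\ell+j}\,\fg^{j^2}\eps^{(\ell+1)j}\cdot G .$$
By \eqref{eq:weil}, the middle factor is $\gamma(\xi_\alpha)/\gamma(b_\alpha\xi_\alpha)$.
\end{proof}

This proves \eqref{eq:term} and with it Theorem \ref{thm:analytic}.

\part{Fourier transform of intersection numbers}

\section{Main Results}
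We keep the notation of \S\ref{s:main_analytic} and assume that $\VV$ is one of the spaces $V$ considered there. Note that $\gamma(\VV)=-1$. The function $u\mapsto\Int(g,u)$ is $\TT$-invariant. We view it as a function $\Int$ on $\cX_\VV$.

\begin{thm}\label{thm:geometric}
The function $\Int$ is locally constant and lies in $L^2(\cX_\VV)$. It satisfies
$$(1-\sF)\Int=2\,(\sv\Lat)|_{\cX_\VV}.$$
\end{thm}

The right hand side will come from the fixed points of $g$ in the generic fiber. Let $\VV_i\subseteq\VV$ be the summand $K_i$. If $K_i$ is a field, let $V_i$ be the hermitian $K_i$-line that is not isomorphic to $\VV_i$. We write $\xi$ for the $L_i$-valued norms on both lines.

\begin{lem}\label{lem:fixed}
The generic fiber of $\cN^g$ is reduced of dimension $0$. Its $C$-points are the triples $z=(i,\tau,T)$, where $K_i$ is a field, $\tau:K_i\to C$ is an $F$-embedding, and $T\subset V_i\oplus\VV_i^\perp$ is a $g$-stable self-dual lattice.
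\end{lem}
\begin{proof}
Since $g$ has distinct eigenvalues, its fixed scheme on the quadric is finite and reduced. It consists of the eigenlines attached to the maps $\tau:K\to C$. The first claim follows because the period map is \'etale.

The modification defined by $\tau:K_i\to C$ only changes $\VV_i\otimes\cO_X$. It replaces this summand by the line bundle $\cO(\infty_\tau-\infty_{\bar\tau})$ on $X\otimes K_i$, where $\infty_\tau$ is the point over $\infty$ given by $\tau$. Line bundles on each component of $X\otimes K_i$ are classified by their degree. So the modification is trivial if and only if $K_i$ is a field.

Assume this, and identify $\VV_i=K_i$. The global sections are then $K_i\Omega$ for a function $\Omega$ with divisor $\infty_{\bar\tau}-\infty_\tau$. The product $\theta=\Omega\bar\Omega$ lies in $L_i^\times$. The map $\Pi(y)=\Omega\bar y$ is an endomorphism of $\cO(\infty_\tau)=\cO+\cO\Omega$, viewed as a bundle on $X$, and $\Pi^2=\theta$. This bundle is stable of slope $1/[K_i:F]$. So the quaternion algebra $K_i\oplus K_i\Pi$ is a division algebra. Thus $\theta$ is not a norm, and $K_i\Omega\cong V_i$. Now apply (M5).
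\end{proof}

For such a point $z$, let $\phi_z(u)\in[0,\infty]$ be the valuation at $z$ of a local equation for $\cZ(u)$. For $u=u_i+u'\in\VV_i\oplus\VV_i^\perp$, put
\begin{equation}\label{eq:Phi}
\Phi_z(u)=\int_{V_i}\frac{1_T(t+u')}{|\xi(u_i)-\xi(t)|_{L_i}}\,dt .
\end{equation}
The Haar measure is normalized such that $(V_i\setminus0)/p^\ZZ$ has volume $1$ for $dt/|\xi(t)|_{L_i}$. Its image under $\xi$ is the restriction to a norm class of the measure in \eqref{eq:kernel}. Indeed, a norm class modulo $p^{2\ZZ}$ has the same volume as $L_i^\times/p^\ZZ$.

\begin{thm}\label{thm:CM}
Let $\Lambda=\LL(T)\cap\VV$ be the vertex lattice of the specialization of $z$. Then $\Phi_z$ takes a constant value $r_z$ on $\Lambda^\vee\setminus\Lambda$, and
$$\phi_z=\max\{\Phi_z-r_z,0\},\qquad\phi_z+\widehat{\phi_z}=\Phi_z .$$
\end{thm}

\section{CM Points}
This section proves Theorem \ref{thm:CM}. We fix $z=(i,\tau,T)$ and write $\LL=\LL(T)$.

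\subsection{A One-dimensional $p$-divisible Group}
Put $\cE=T\otimes\cO_X$, $\cE'=\VV\otimes\cO_X$ and $\cE^+=\cE+\cE'$. Then
$$\cE^+\cong\cO(1/h)\oplus(\VV_i^\perp\otimes\cO_X),\qquad h=[K_i:F],$$
and $\cE^+/\cE$ has length $1$. By \cite[\S5]{SW1}, this modification comes from a one-dimensional $p$-divisible group $G$ over $O_C$ with Tate module $T$. Its universal cover is the sheaf of sections of $\cE^+$, and its logarithm is the projection to $\cE^+/\cE$. In particular, $G(O_C)=H/T$ with $H=H^0(X,\cE^+)\supset\VV$.

The generic fiber $G_\eta$ is a disjoint union of open unit discs. Let $v_G$ be the valuation of a coordinate on the identity component, extended by $0$ to the other components. For $r>0$, the closed disc $\DD_r=\{v_G\geq r\}$ is a subgroup.

\begin{lem}\label{lem:vG}
For $u\in\VV$, we have $v_G(u)=\Phi_z(u)$.
\end{lem}
\begin{proof}
The identity component of $G$ has Tate module $T^0=T\cap V_i$ and universal cover $H^0(X,\cO(1/h))$. For a point $y=(y_0,y_1,\dots)$ of this universal cover, put $\nu(y)=\lim p^{hn}v_G(y_n)$. By Weierstrass preparation, $v_G(y_0)$ is the sum of the $v_G(y_n+t)$ over the $p^n$-torsion points $t$ of the identity component. Letting $n\to\infty$, we find that $v_G(y_0)$ is the average of $\nu$ over $y+T^0$.

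A non-zero endomorphism of $\cO(1/h)$ is a quasi-isogeny modulo $p$. It multiplies $\nu$ by $p^{\mathrm{height}}$, which is the inverse absolute value of its reduced norm. With notation as in the proof of Lemma \ref{lem:fixed}, we have $u_i+a\Omega=(u_i+a\Pi)(1)$. The reduced norm of $u_i+a\Pi$ over $L_i$ is $u_i\bar u_i-\theta a\bar a$. So $\nu(u_i+t)$ is a constant multiple of $|\xi(u_i)-\xi(t)|_{L_i}^{-1}$ for $t\in V_i$.

The point $u$ lies on the identity component if and only if $t+u'\in T$ for some $t\in V_i$, and it is then represented by $u_i-t$. Hence $v_G$ and $\Phi_z$ are proportional on $\VV$. For small $0\neq u\in\VV_i$, both increase by $1$ when $u$ is replaced by $pu$. For $\Phi_z$, this is because $\int_{p^{-1}T^0\setminus T^0}dt/|\xi(t)|_{L_i}=1$. So the constant is $1$.
\end{proof}

\subsection{Adding a Hyperbolic Plane}
Let $\VV^\sharp=\VV\oplus Fe\oplus Ff$ with $e,f$ isotropic and $(e,f)=1$. Let $\cN^\sharp$ be its Rapoport--Zink space, so that $\cN=\cZ(e)\cap\cZ(f)$. Put $T^\sharp=T\oplus Oe\oplus Of$ and $\LL^\sharp=\LL\oplus We\oplus Wf$. For $y$ in a scalar extension of $\VV$, consider the Eichler transformation
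$$E_y(e)=e,\qquad E_y(u)=u-(u,y)e,\qquad E_y(f)=f+y-\tfrac12(y,y)e .$$
It is orthogonal and additive in $y$. For $y\in H$, put $T_y=E_yT^\sharp\subset\VV^\sharp\otimes B_e$.

Near $\infty$ we may write $y=y'+y''$ with $y'\in\cE'$ and $y''\in\cE$. Then $E_{y'}$ preserves $\VV^\sharp\otimes\cO_X$ and $E_{y''}$ preserves $T^\sharp\otimes\cO_X$. So $T_y$ is a point of $\cN^\sharp(O_C)$. It only depends on $y$ modulo $T$. The construction works over any perfectoid base, so by (M5) and \cite[Prop.~10.2.3]{SW2} it defines a morphism of rigid spaces
$$\iota:G_\eta\longrightarrow\cN^\sharp_{\eta,C}.$$
Let $\mathsf h(y)$ be the valuation at $\iota(y)$ of a local equation for $\cZ(f)$. This is a continuous function from the Berkovich space of $G_\eta$ to $[0,\infty]$. For $u\in\VV$ we have $\iota(u)=E_u(z)$ and $E_{-u}f=f-u-\frac12(u,u)e$. Since $z$ lies on $\cZ(e)$ and $\cZ(f)$, (M3) gives
\begin{equation}\label{eq:h_phi}
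\mathsf h(u)=\phi_z(u).
\end{equation}

Let $H^\circ\subseteq H$ be the subgroup of those $y$ that can be written as $y_0+y_\infty$ with $y_0\in T\otimes R_0$ and $y_\infty\in\VV\otimes R_\infty$. The element $y_\infty$ is unique modulo $M(T)$. Evaluating it defines a homomorphism
$$\delta:H^\circ/T\longrightarrow(\VV\otimes\breve F)/\LL .$$
Note that $\VV\subset H^\circ$, and that $\delta(u)=u$ for $u\in\VV$.

\begin{lem}\label{lem:delta}
Let $y\in H$.
\begin{enumerate}
\item We have $y\in H^\circ$ if and only if $p^{-1}e\notin\LL(T_y)$. In this case $\LL(T_y)=E_{\delta(y)}\LL^\sharp$.
\item If $y\in H^\circ$ and $a$ represents $\delta(y)$, then $\sigma a-a\in\LL+\sigma\LL$.
\item We have $\mathsf h(y)>0$ if and only if $y\in\cH:=\ker\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $y=y_0+y_\infty$, then $E_{y_0}$ preserves $T^\sharp\otimes R_0$ and $E_{y_\infty}$ preserves $\VV^\sharp\otimes R_\infty$. So $M(T_y)=E_{y_\infty}M(T^\sharp)$. This gives the formula for $\LL(T_y)$, and that lattice does not contain $p^{-1}e$.

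Conversely, assume that $p^{-1}e\notin\LL(T_y)$. We always have $e\in M(T_y)$, so $(e,M(T_y))\subseteq A_{\inf}$. By self-duality, $(e,\LL(T_y))=W$. Since $A_{\inf}$ is local, some element of $M(T_y)$ pairs to $1$ with $e$. Modulo $e$, it has the form $f+y+t$ with $t\in T\otimes R_0$. Thus $y+t\in\VV\otimes R_\infty$.

(2) The lattice $E_a\LL^\sharp$ is special, so $\LL^\sharp+E_{\sigma a-a}\sigma\LL^\sharp$ has length $1$ over $\LL^\sharp$. Its projection to $\VV\otimes\breve F$ contains $\LL+\sigma\LL$ and $\sigma a-a$.

(3) The condition $\mathsf h(y)>0$ means that $f\in\LL(T_y)$. This implies $p^{-1}e\notin\LL(T_y)$. By (1), it is then equivalent to $\delta(y)=0$.
\end{proof}

\begin{prop}\label{prop:disc}
There is a rational number $r_z>0$ such that $\mathsf h=\max\{v_G-r_z,0\}$ on $G(O_C)$.
\end{prop}
\begin{proof}
We begin with an observation. Suppose that $\mathsf h$ is positive at the Gauss point of a coset $y+\DD_r$. By continuity, it is positive at the Gauss point of $y+\DD_{r'}$ for some rational $r'<r$. It is then positive on all but finitely many residue classes of this disc. Since $\cH$ is a group, it follows that $\DD_{r'}\subseteq\cH$.

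Small discs $\DD_r$ lie in $\cH$ because $\mathsf h(0)=\infty$. Put $r_z=\inf\{r\mid\DD_r\subseteq\cH\}$. Then $r_z>0$, since otherwise $\phi_z$ would be positive on all of $\VV_i$. Let $\DD^\circ=\{v_G>r_z\}$.

By Lemma \ref{lem:delta}, all points of $\cH$ specialize to $\LL^\sharp$. So on each coset of $\DD^\circ$ in $\cH$, the function $\mathsf h$ is the valuation of an analytic function, namely the pullback of a local equation for $\cZ(f)$. This function vanishes only at $y=0$, because $f\in T_y$ is equivalent to $y\in T$. The zero is simple. Indeed, if $l$ spans the Hodge line of $z$, then $E_{y'}l$ spans that of $T_y$. The function $(f,E_{y'}l)=-(y',l)$ vanishes along $\cZ(f)$ by (M5), and it is a non-zero multiple of $\log_G(y)$.

Therefore $\mathsf h=v_G-c$ on $\DD^\circ$ for a rational number $c\leq r_z$. On any other coset in $\cH$, the function $\mathsf h$ is a positive constant. If $c<r_z$ or if another coset exists, then our observation contradicts the definition of $r_z$.
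\end{proof}

By \eqref{eq:h_phi} and Lemma \ref{lem:vG}, we have shown that $\phi_z=\max\{\Phi_z-r_z,0\}$. In particular, $\{\Phi_z>r_z\}=\Lambda$. The next proposition determines $r_z$.

\begin{prop}\label{prop:boundary}
We have $\Phi_z=r_z$ on $\Lambda^\vee\setminus\Lambda$.
\end{prop}
\begin{proof}
Put $\DD=\DD_{r_z}$. We need to show that $\Lambda^\vee$ maps to $\DD$. The reduction of this disc is the additive group $\DD/\cH=\mathbb G_a(k)$. As $\DD$ is quasi-compact, $\iota|_\DD$ extends to an admissible blow-up of its standard formal model. So over a dense open $U\subseteq\mathbb G_a$, the specialization of $\iota$ is a morphism $U\to\cN^\sharp_\red$.

Its generic point does not map to $\cZ(p^{-1}e)$. Otherwise, a neighborhood of the Gauss point of $\DD$ would specialize into $\cZ(p^{-1}e)$. Such a neighborhood meets $\cH$, which contradicts Lemma \ref{lem:delta} (1). After shrinking $U$, all residue classes in $U$ thus lie in the group $H^\circ/T$. Hence $\DD\subseteq H^\circ/T$, and we obtain an injective homomorphism
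$$\bar\delta:\mathbb G_a(k)\longrightarrow(\VV\otimes\breve F)/\LL .$$
We can recover $\delta(y)$ as the $\VV$-component of any element of $\LL(T_y)$ that pairs to $1$ with $e$. By (M2), $\bar\delta$ is therefore a morphism of perfect schemes on $U$. By additivity it is a morphism on all of $\mathbb G_a$, with values in some $p^{-N}\LL/\LL$.

By Lemma \ref{lem:delta} (2), $\bar\delta$ is $\sigma$-invariant modulo $\LL^{(d)}$. So it takes finitely many values modulo $\LL^{(d)}$. Since $\mathbb G_a$ is connected, $\bar\delta$ takes values in
$$\mathcal P=\{a\in\LL^{(d)}\mid\sigma a-a\in\LL^{(1)}\}/\LL .$$
The projection $\mathcal P\to\LL^{(d)}/\LL^{(d-1)}\cong k$ is injective. Indeed, if $a\in\LL^{(j)}\setminus\LL^{(j-1)}$ with $1\leq j<d$, then $\sigma a\notin\LL^{(j)}$. The composition of $\bar\delta$ with this projection is an injective endomorphism of the perfect affine line, so it is surjective. Hence $\bar\delta$ has image $\mathcal P$.

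Every $u\in\Lambda^\vee$ satisfies $\delta(u)\in\mathcal P$. It follows that $u\in\DD+\cH=\DD$.
\end{proof}

\subsection{The Fourier Transform}
\begin{proof}[Proof of Theorem \ref{thm:CM}]
It remains to prove that $\phi_z+\widehat{\phi_z}=\Phi_z$. We first show that $\widehat{\Phi_z}=\Phi_z$. Let $\Psi$ be the average of $1_T$ under the norm one group of $K_i$, viewed in $L^2(L_i)\otimes C_c^\infty(\VV_i^\perp)$. Let $\sF'$ be the tensor product of the $i$-th factor of $\sF$ with $\gamma(\VV_i^\perp)^{-1}$ times the Fourier transform. Since $T$ is self-dual, $\sF'\Psi=\Psi$. Hence $\sF'\sv_i\Psi=-\sv_i\Psi$. By \eqref{eq:kernel}, the restriction of $\sv_i\Psi$ to the norm class of $\VV_i$ is $[L_i:F]\Phi_z$. On that class, $\sF'$ is $\gamma(\VV)^{-1}=-1$ times the Fourier transform. So $\widehat{\Phi_z}=\Phi_z$.

The sets $\{\Phi_z\geq r\}$, $0<r<\infty$, are open subgroups of $\VV$ by Lemma \ref{lem:vG}, and they are bounded by \eqref{eq:Phi}. They form a strictly decreasing chain of lattices $(\Lambda_j)_{j\in\ZZ}$, which we index such that $\Lambda_0=\Lambda$. For suitable $a_j>0$, we have the $L^2$-convergent sums
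$$\Phi_z=\sum_{j\in\ZZ}a_j1_{\Lambda_j},\qquad\phi_z=\sum_{j\geq0}a_j1_{\Lambda_j},\qquad\widehat{\Phi_z}=\sum_{j\in\ZZ}a_j\mathrm{vol}(\Lambda_j)1_{\Lambda_j^\vee}.$$
The second formula uses that $r_z$ is a value of $\Phi_z$, see Proposition \ref{prop:boundary}.

A positive linear combination of the indicator functions of a chain determines the chain and the coefficients. So the Fourier transform permutes the terms $a_j1_{\Lambda_j}$ and reverses their order. In particular, $\Lambda^\vee$ belongs to the chain. It equals $\Lambda_{-1}$ by Proposition \ref{prop:boundary}. The permutation is therefore $j\mapsto-1-j$, which gives $\widehat{\phi_z}=\Phi_z-\phi_z$.
\end{proof}

\section{The Fixed Point Cycle}
We may replace $\Gamma$ by a subgroup of finite index.

\begin{lem}\label{lem:proper}
For $\Gamma$ small enough, $\Gamma\backslash\cN^g$ is the $p$-adic completion of a projective $W$-scheme $Y$ with finite \'etale generic fiber.
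\end{lem}
\begin{proof}
The vertex lattice of a point of $\cN^g(k)$ is $g$-stable. There are finitely many such lattices modulo $\Gamma$. So for small $\Gamma$, the quotient exists in the Zariski topology and has a proper reduced subscheme.

We show that it is $p$-adic by the constant slope argument of \cite[\S4.4]{LM}. Let $R$ be an integral quotient of characteristic $p$ of a complete local ring of $\cN^g$. The universal $p$-divisible group with its tensors algebraizes over $\Spec R$. It yields an isocrystal of rank $m$ with an action of $F[g]$. This isocrystal splits into summands of rank one over the field factors of $F[g]$. Each summand is isoclinic at every point. Its slope is determined by its determinant and hence constant. So $\Spec R$ lies in the supersingular locus, which by (M1) means that it maps to $\cN_\red$. Thus $p$ generates an ideal of definition of $\cN^g$.

By (M1), the Hodge bundle is ample on the reduced subscheme. So the quotient algebraizes. The claim on the generic fiber is Lemma \ref{lem:fixed}.
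\end{proof}

\begin{prop}\label{prop:decomp}
There is a Schwartz function $\phi_{\mathrm{vert}}$ on $\VV$ with $\widehat{\phi_{\mathrm{vert}}}=-\phi_{\mathrm{vert}}$ such that
$$\Int(g,u)=\sum_{t\in\Gamma}\phi(tu),\qquad\phi=\phi_{\mathrm{vert}}+\sum_z\phi_z,$$
for all $u$ with $(g,u)$ regular. Here $z$ runs through representatives of the finite set $\Gamma\backslash\cN^g(O_C)$.
\end{prop}
\begin{proof}
Apply \eqref{eq:cone}, equivariantly for $\Gamma$, to the map $(1,g)$ on $S=\cN$. The cone has dimension $m-1$ and lies in a vector bundle of rank $m-2$ over $Y$. By Riemann--Roch \cite[\S\S18.3, 20.1]{Fulton}, the class of $\cO_{\mathrm{graph}(g)}\Lt\cO_{\Delta(\cN)}$ on $Y$ is a rational combination of integral subschemes of dimension $\leq1$. The intersection is transversal in the generic fiber. So every horizontal curve occurs with coefficient $1$.

We obtain $\Int(g,u)$ by pulling this class back to $\cN^g$ and applying $\chi(-\Lt\cO_{\cZ(u)})$. This operation is additive, since $\cZ(u)\cap\cN^g$ is a proper scheme. Points contribute $0$. The preimage of a vertical curve is a $\Gamma$-orbit of projective curves, to which (M4) applies. A horizontal curve in $\cN^g$ meets $\cZ(u)$ with length $\sum\phi_z(u)$, the sum being over its $O_C$-points.
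\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geometric}]
By Theorem \ref{thm:CM}, the function $\phi$ of Proposition \ref{prop:decomp} is admissible. It has compact support and is locally constant on the set of invertible $u$, where $\Gamma$ acts properly. So $\Int$ is locally constant. Since $\Int$ is $\TT$-invariant, it equals $\phi^\natural$ and lies in $L^2$. Lemma \ref{lem:F} (1) and Theorem \ref{thm:CM} give
$$(1-\sF)\Int=(\phi+\widehat\phi\,)^\natural=\sum_{z\in\Gamma\backslash\cN^g(O_C)}\Phi_z^\natural=\sum_{z\in\cN^g(O_C)}\Phi_z .$$
The last equality holds because its right hand side is $\TT$-invariant.

Fix $i$ and $\tau$, and sum \eqref{eq:Phi} over $T$. We have $\sum_T1_T(t+u')=\Lat(g,t+u')$. So by \eqref{eq:kernel}, the result is $[L_i:F]^{-1}\sv_i\Lat$ on $\cX_\VV$. There are $2[L_i:F]$ embeddings $\tau$. Hence each $i$ for which $K_i$ is a field contributes $2\sv_i\Lat$.

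If $K_i$ is split, then membership in $\cX_\VV$ does not depend on $\xi_i$. Since $\Lat$ vanishes on $\cX_\VV$, so does $\sv_i\Lat$. Summing over $i$ proves the theorem.
\end{proof}

\section{Proof of the AFL}
\begin{proof}[Proof of Theorem \ref{thm:main}]
The space $\VV$ has no self-dual lattice, so $\Orb(g,u,0)=0$ by Corollary \ref{cor:FL}. We prove by induction on $m$ that
$$\Theta(g,u)=2\,\del(g,u)-\Int(g,u)\log p$$
vanishes. By Propositions \ref{prop:descent_orb} and \ref{prop:descent_int}, this holds unless $P\in\cR$ and $(u,u),(gu,u)\in O$.

Assume that $(u,u)$ is a unit. This cannot happen for $m=2$. After replacing $g$ by $-g$ if necessary, $1-d$ is a unit. The space $u^\perp$ again has a discriminant of even valuation and no self-dual lattice. The same two propositions and the induction hypothesis give $\Theta(g,u)=\Theta(g^\flat,u^\flat)=0$.

Now let $g$ have distinct eigenvalues and $P\in\cR$, and view $\Theta$ as a function on $\cX_\VV$. It is locally constant and square integrable. We have just shown that it is supported on $\{\tr\xi\in pO\}$. Recall that $\sF$ commutes with restriction to $\cX_\VV$. By \eqref{eq:analytic}, Theorem \ref{thm:geometric} and Corollary \ref{cor:FL},
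$$(1-\sF)\Theta=2\log p\cdot(\sv\Orb_0-\sv\Lat)|_{\cX_\VV}=0 .$$
So $\Theta=0$ by Lemma \ref{lem:F} (2).

Finally, the elements with distinct eigenvalues are dense in $\mathrm O(\VV)$, and $\Theta(g,u)$ is locally constant in $g$. Hence $\Theta$ vanishes on all regular pairs.
\end{proof}

\end{document}
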